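# β-ensembles with complex potentials or complex temperature: theta expansions, free energy and zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guionnet, Kozlowski and Little expanded the partition function of a β-ensemble with a complex polynomial potential when β is an even integer and the equilibrium measure has one regular cut. We prove an all-order theta-function expansion for every β > 0 and any number of regular cuts, and we show that almost every complex potential is regular. This proves the max–min formula for the free energy almost everywhere and determines the limiting distribution of the zeros of the partition function on the whole space of potentials. For regular real potentials the expansion holds at every complex β with Re β > 0, although the integral then has exponentially large cancellations. We remove these by deforming the contour in the space of Jacobi matrices.

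## 1. Introduction and results

### 1.1 The integral

Fix $\kappa\ge2$ and distinct $\alpha,\alpha'\in\{0,\dots,\kappa-1\}$. Let $\mathcal P\cong\mathbb C^{\kappa-1}$ be the space of polynomials of degree less than $\kappa$ without constant term, and let $\mathcal V=z^\kappa/\kappa+\mathcal P$. A *contour* is a smooth simple oriented curve $\Gamma$ which, outside a compact set, arrives along the ray $\arg z=2\pi\alpha/\kappa$ and leaves along the ray $\arg z=2\pi\alpha'/\kappa$.

For $z$ preceding $w$ on $\Gamma$, let $L(z,w)=L(w,z)$ be the continuous branch of $\log(w-z)$ whose imaginary part is $2\pi\alpha'/\kappa$ on the outgoing ray. For $V\in\mathcal V$, $f\in\mathcal P$ and $\Re\beta>0$, put $b=\beta/2$ and
$$
Z_N(\beta,V;f)=\int_{\Gamma^N}W\,dz,\qquad
W=\exp\Big\{\beta\sum_{i<j}L(z_i,z_j)-N\beta\sum_iV(z_i)+\sum_if(z_i)\Big\}.
$$
We omit $f$ when it is zero. For even $\beta$ this is the integral of [GKL]. For $\Gamma=\mathbb R$ it is the usual β-ensemble.

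The value does not depend on $\Gamma$. Indeed, any two contours are joined by a compactly supported smooth isotopy. The derivative of the pulled-back integrand along the isotopy is the divergence of a rapidly decaying vector field, which is absolutely continuous because $\Re\beta>0$.

The max–min energy is
$$
\mathcal E(V)=\max_\Gamma\min_\mu I_V[\mu],\qquad I_V[\mu]=-\iint\log|z-w|\,d\mu\,d\mu+2\int\Re V\,d\mu .
$$
Here $\mu$ ranges over probability measures on $\Gamma$, and $\Gamma$ ranges over the admissible sets of [KS]. These are the connected finite unions of $C^1$ arcs that tend to infinity in the two chosen sectors of growth of $\Re V$ and in no other such sector.

### 1.2 Previous results

For real off-critical potentials and $\beta>0$, Borot and Guionnet [BG] proved the all-order multi-cut expansion. See also [CGM, CFWW] for $\beta=2$.

For complex potentials, theta-function asymptotics were derived heuristically by Bonnet, David and Eynard [BDE] and, to all orders, by Eynard [E]. The best general theorem I know is that of Guionnet, Kozlowski and Little [GKL], which requires one regular cut and $\beta\in2\mathbb N$. For $\beta=2$, Riemann–Hilbert methods give one-cut expansions for cubic and quartic potentials [BDY, BGM] and multi-cut asymptotics of the orthogonal polynomials [BM, BBDY].

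The max–min problem was solved by Kuijlaars and Silva [KS]; see also Bertola [Be]. Regularity of its solution is an open condition [BBGMT]. In [GKL] it is stated as an expectation that the critical potentials have measure zero. Generic regularity on the real line is due to Kuijlaars and McLaughlin [KM].

I know of no earlier expansion for general potentials at non-real $\beta$.

### 1.3 New results

Let $\nu$ be the semicircle law on $[-2,2]$. A contour $\Gamma$ and a probability measure $\mu$ on it form a *regular pair* for $V$ if the following hold.

* **(R1)** $\mu=\sum_{h=1}^q\epsilon_h(\gamma_h)_*\nu$ with all $\epsilon_h>0$. Each $\gamma_h$ is holomorphic and injective near $[-2,2]$ and maps a real neighbourhood of $[-2,2]$ into $\Gamma$, preserving orientation. The cuts $\sigma_h=\gamma_h([-2,2])$ are disjoint.
* **(R2)** The function $\Phi(z)=V(z)-\int L(z,w)\,d\mu(w)$ equals a constant $\ell_h$ on $\sigma_h$. The function $\Psi=\Re(\Phi-\ell_1)$ vanishes on $\sigma=\bigcup\sigma_h$ and is positive on $\Gamma\setminus\sigma$.

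These are the usual off-criticality conditions: square-root edges, no interior zero of the density, and strict inequality off the support. They include the hypothesis of [GKL]. Put $\rho=d\mu/dz$, with $\arg\rho(z)=-\lim_{w\to z}\Im L(z,w)$, and define
$$
\mathcal I=2\mu(V)-\iint L\,d\mu\,d\mu,\qquad
\mathcal F=(b-1)\big(\mu(\log\rho)+\log b\big)+b\log\frac{2\pi}{e}-\log\Gamma(b),
$$
$$
\mathcal N=N^{\,bN+\frac12+q\varkappa}\,e^{-bN^2\mathcal I+N\mathcal F+N\mu(f)},\qquad \varkappa=\frac{b+b^{-1}-3}{12}.
$$
Here $\Gamma(b)$ is Euler's Gamma function.

Let $\Delta$ be the monic polynomial whose roots are the $2q$ endpoints of the cuts. For $m\in\mathbb C^q$ with $\sum m_h=0$, let $\omega_m$ be the unique measure on $\sigma$ of the form $p(z)\,dz/\sqrt{\Delta(z)}_+$, with $\deg p\le q-2$, such that $\omega_m(\sigma_h)=m_h$. These are the normalized holomorphic differentials of the curve $y^2=\Delta$. Put $\tau(m)=\iint L\,d\omega_m\,d\omega_m$. For a polynomial $P$, define
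$$
\Theta_N[P]=\sum_{\substack{m\in\mathbb Z^q-N\epsilon\\ \sum m_h=0}}P(m)\exp\Big\{b\tau(m)+\omega_m\big(f+(b-1)\log\rho\big)-N\beta\,m\cdot\ell\Big\}.
$$
We will see that $\Re\,b\tau$ is negative definite in the cases below. Thus $\Theta_N[1]$ is a Riemann theta function with characteristics, and $\Theta_N[P]$ is a combination of its derivatives. If $q=1$, then $\Theta_N[P]=P(0)$.

**Theorem 1 (expansion).** Let $(\Gamma,\mu)$ be a regular pair for $V$. Assume either

* **(I)** $\beta>0$; or
* **(II)** $\Gamma=\mathbb R$, $V$ is real, and $\Re\beta>0$.

There are $C_*\ne0$ and polynomials $P_j$, all independent of $N$, such that for every $k$,
$$
Z_N(\beta,V;f)=C_*\,\mathcal N\Big(\Theta_N[1]+\sum_{j=1}^kN^{-j}\Theta_N[P_j]+O(N^{-k-1})\Big).
$$
The estimate is locally uniform in $(\beta,f)$. The constant $C_*$ is holomorphic in $f$, and also in $\beta$ in case (II).

**Theorem 2 (generic regularity).** Almost every $V\in\mathcal V$ has a regular pair with $\Re\mathcal I=\mathcal E(V)$. The exceptional set has Hausdorff dimension at most $2\kappa-3$.

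**Theorem 3 (free energy and Lee–Yang zeros).** Fix $\beta>0$.

1. For almost every $V\in\mathcal V$,
$$\log|Z_N(\beta,V)|=-bN^2\mathcal E(V)+bN\log N+N\Re\mathcal F+O(\log N).$$
2. We have $N^{-2}\log|Z_N|\to-b\mathcal E$ in $L^1_{\rm loc}(\mathcal V)$. The zero divisors satisfy
$$N^{-2}[Z_N=0]\longrightarrow-\frac{ib}{\pi}\,\partial\bar\partial\mathcal E$$
as currents on all of $\mathcal V$.
3. Suppose $V$ has a regular pair. Then $N\operatorname{dist}(V,\{Z_N=0\})$ tends to infinity if $q=1$, and stays bounded as $N\to\infty$ if $q\ge2$.

**Corollary 4 (Fisher zeros).** In case (II), the number of zeros of $\beta\mapsto Z_N(\beta,V)$ in any compact subset of $\{\Re\beta>0\}$ is bounded in $N$. If $q=1$, there are none for large $N$.

The expansion is not proved at critical potentials, or when $\beta$ and $V$ are both non-real.

### 1.4 Method

The argument of [GKL] rests on the bound $|Z_N|\ge c\int|W|\,|dz|$. With several cuts, $Z_N$ can vanish. For non-real $\beta$, the ratio of the two integrals is exponentially small even for the Gaussian potential.

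We use only upper bounds. Section 3 gives one that is sharp up to a power of $N$. The loop equations, applied without dividing by the partition function, then give a linear differential equation that determines the expansion.

Several ingredients are borrowed. The maps $\gamma_h$ come from [GKL], and comparison with the Gaussian ensemble by a change of variables comes from Shcherbina [S]. The sum over filling fractions follows [BDE, BG], and the loop equations follow [J, BG]. We use the tridiagonal model of Dumitriu and Edelman [DE], expanded about its minimizer as in [KRV]. The use of period coordinates in Section 6 follows [Be].

Throughout, $c,C>0$ denote constants independent of $N$, and $N$ is large. In Sections 2–5, all estimates are locally uniform in $(\beta,f)$.

## 2. Comparison with Gaussian ensembles

In both cases (I) and (II), we have $\Re(\beta L)=\Re\beta\,\log|z-w|$ and $\Re(\beta\Phi)=\Re\beta\,\Re\Phi$.

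### 2.1 An energy bound

For a compactly supported real measure $\varrho$ of total mass zero, put $\mathcal D(\varrho)=-\iint\log|z-w|\,d\varrho\,d\varrho$. Let $|\varrho|_*$ be the supremum of $|\varrho(\phi)|$ over $C^1$ functions supported in a fixed large disc with $|\nabla\phi|\le1$. Since $2\pi\mathcal D(\varrho)$ is the Dirichlet integral of the potential of $\varrho$,
$$|\varrho|_*^2\le C\mathcal D(\varrho).\tag{1}$$

Put $\Xi=\sum\delta_{z_i}-N\mu$. Expanding about $N\mu$ gives
$$
W=\exp\Big\{-bN^2\mathcal I+b\iint_{z\neq w}L\,d\Xi\,d\Xi-N\beta\,\Xi(\Phi)+\sum f(z_i)\Big\}.\tag{2}
$$

**Lemma 5.** On $\Gamma^N$,
$$|W|\le|\mathcal N|\exp\Big\{CN-c|\Xi|_*^2-cN\sum\Psi(z_i)-\sum|z_i|\Big\}.$$

*Proof.* We use Onsager's smearing argument. Replace each $\delta_{z_i}$ by the uniform probability measure on the circle of radius $1/N$ about $z_i$, obtaining $\tilde\Xi$. Subharmonicity and the Lipschitz continuity of the potential of $\mu$ give
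$$\iint_{z\ne w}\log|z-w|\,d\Xi\,d\Xi\le N\log N+CN-\mathcal D(\tilde\Xi).$$
Also $|\Xi-\tilde\Xi|_*\le1$. Now use (1), (2) and the bound $|f(z)|+|z|\le C(1+\Psi(z))$ on $\Gamma$. ∎

### 2.2 Coordinates near the cuts

Let $\Omega_r$ be the interior of the ellipse with foci $\pm2$ and major semi-axis $r$. Choose $r_0>2$ so that the $\gamma_h$ are holomorphic and injective near $\overline\Omega_{r_0}$, have disjoint images, and satisfy $\gamma_h(\Omega_{r_0})\cap\Gamma=\gamma_h((-r_0,r_0))$. The kernels
$$K_{hh'}(x,y)=L(\gamma_h(x),\gamma_{h'}(y))-\delta_{hh'}\log|x-y|$$
extend holomorphically to a neighbourhood of $\overline\Omega_{r_0}^{\,2}$, and $K_{hh}(x,x)=\log\gamma_h'(x)$. Put
$$w_h=(1-b)\log\gamma_h'+f\circ\gamma_h.$$
Functions and measures are now $q$-tuples, and pairings include a sum over $h$.

Suppose that $n_h$ particles lie at the points $\gamma_h(x_{h,i})$, with $x_{h,i}\in(-r_0,r_0)$. Set
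$$m_h=n_h-N\epsilon_h,\qquad \xi_h=\sum_i\delta_{x_{h,i}}-n_h\nu,$$
$$Q(m,\xi)=\iint K\,d(\xi+m\nu)\,d(\xi+m\nu)+\sum_h\Big(\frac{m_h}2\xi_h(x^2)-\frac{m_h^2}4\Big).$$
Thus $Q(m,\xi)=K(\xi,\xi)+2\xi(\phi_m)+Q(m,0)$, where $\phi_m$ is holomorphic and linear in $m$.

Define the Gaussian density $\pi_n$, of total integral one, and the constant $G_n$ by
$$G_n\pi_n(x)=e^{3bn^2/4}\prod_{i<j}|x_i-x_j|^\beta\,e^{-n\beta\sum x_i^2/4}.$$
Put $\pi_{\mathbf n}=\prod_h\pi_{n_h}$. Then
$$
W\,dz=\Pi(\mathbf n)\,e^{S}\pi_{\mathbf n}\,dx,\qquad S=bQ(m,\xi)+\xi(w),\tag{3}
$$
where
$$\Pi(\mathbf n)=e^{-bN^2\mathcal I-N\beta m\cdot\ell}\prod_hG_{n_h}e^{n_h\nu(w_h)}.$$

To check (3), let $\zeta(x)=x^2/4-1/2-\int\log|x-y|\,d\nu(y)$, which vanishes on $[-2,2]$. The function $\Phi\circ\gamma_h-\epsilon_h\zeta$ is real analytic, so it equals $\ell_h$ on all of $(-r_0,r_0)$. Moreover,
$$\iint_{\ne}\log|x-y|\,d(\xi_h+m_h\nu)^{\otimes2}=\iint_{\ne}\log|x-y|\,d\xi_h^{\otimes2}+2m_h\xi_h(x^2/4-\zeta)-m_h^2/4 .$$
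Divide (2) by its Gaussian analogue. The terms containing $\zeta$ cancel. The diagonal of $K$, the Jacobians $\gamma_h'$ and $f$ combine to give $w$.

Mehta's integral reads
$$\frac{G_n}{n!}=e^{3bn^2/4}(2\pi)^{n/2}(nb)^{-n/2-bn(n-1)/2}\prod_{j=1}^n\frac{\Gamma(jb)}{\Gamma(b)}.$$
The Stirling and Euler–Maclaurin formulas give
$$\log\frac{G_n}{n!}\sim\big((b-1)n+\varkappa\big)\log n+n\Big[(b-1)\big(\log b-\tfrac12\big)+\log\frac{2\pi}{\Gamma(b)}\Big]+\sum_{j\ge0}c_j(b)n^{-j},$$
with holomorphic $c_j$. The differential entropy of $\nu$ is $\log2\pi-\frac12$. Hence, for $\sum n_h=N$ and $|m|=O(\sqrt N)$,
$$
\frac{N!\,\Pi(\mathbf n)}{\prod n_h!}=C_0\,\mathcal N\exp\Big\{-N\beta m\cdot\ell+\sum_hm_h\big[(b-1)\log\epsilon_h+\nu(w_h)\big]+r_N(m)\Big\}.\tag{4}
$$
Here $C_0\ne0$ and $r_N(m)=O((1+|m|^2)/N)$. The remainder $r_N$ has a full expansion in $1/N$ whose coefficients are polynomials in $m$. If $\sum n_h=N-O(1)$, then (4) holds up to a factor of modulus $N^{O(1)}$.

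### 2.3 Positivity

Fix $a$ and $d>0$ with $2<a-d$ and $r:=a+6d<r_0$, and put $I=[-a-4d,a+4d]$. Let $\|\xi\|$ be the supremum of $|\xi(\phi)|$ over holomorphic $\phi$ bounded by one on $\Omega_r$. Then $|Q|\le C(|m|+\|\xi\|)^2$.

Multiplying $\phi_h\circ\gamma_h^{-1}$ by a fixed cutoff shows that, for measures carried by $\bigcup\gamma_h(I)$,
$$|m|+\|\xi\|\le C|\Xi|_*.\tag{5}$$
Consequently, for $\sum n_h=N$, $|m|=O(\sqrt N)$ and $0\le t\le1$,
$$|\pi_{\mathbf n}e^{tbQ}|\le e^{CN-c\|\xi\|^2}\quad\text{on }I^N.\tag{6}$$
For $t=1$ this follows from Lemma 5 and (3)–(5). For $t=0$ it is the Gaussian case of the same lemma. Geometric interpolation gives the other values.

Define $e_k(2\cos\vartheta)=\sqrt{2/k}\cos k\vartheta$ for $k\ge1$, with one copy for each cut. On $[-2,2]$ we have $-\log|x-y|=\sum_ke_k(x)e_k(y)$. We identify a function, modulo constants on each cut, with its coefficients in this basis, and write $\phi\cdot\psi$ for the bilinear $\ell^2$ product. Holomorphic functions have exponentially decaying coefficients. The kernel $K$ becomes a symmetric matrix $\mathsf K$ with exponentially decaying entries.

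For a finitely supported or exponentially decaying sequence $y$, let $\xi_y$ be the measure on the copies of $[-2,2]$ with zero mass on each and with moments $\xi_y(e_k)=y_k$. Let $\Xi$ be the image of $m\nu+\xi_y$ on $\sigma$. The definition of $Q$ gives
$$\iint L\,d\Xi\,d\Xi=Q(m,\xi_y)-y\cdot y.\tag{7}$$
Take $m,y$ real with $\sum m_h=0$. By (1), (5) and (7),
$$|y|^2-\Re Q=\mathcal D(\Xi)\ge c(|m|^2+|Q|).$$
Since $|y|^2\le\mathcal D(\Xi)+|Q|$, it follows that
$$|y|^2-\Re Q(m,\xi_y)\ge c(|m|^2+|y|^2).\tag{8}$$
In particular, $1-t\mathsf K$ has uniformly positive real part for $0\le t\le 1$, so it is invertible on $\ell^2$.

The principal-value Cauchy transform of $\omega_m$ vanishes on $\sigma$. Hence $\int L(z,\cdot)\,d\omega_m$ is constant on each cut, and $\omega_m$ is the unique stationary point of (7) in $y$. Therefore
$$\omega_m=m\nu+\xi_{y_*},\qquad y_*=(1-\mathsf K)^{-1}\phi_m,\qquad \tau(m)=Q(m,0)+\phi_m\cdot y_*.\tag{9}$$
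For real $m$, constancy of the potential also gives $\tau(m)=\iint L\,d\omega_m\,d\overline{\omega_m}$. Thus
$$\Re\tau(m)=-\mathcal D(\Re\omega_m)-\mathcal D(\Im\omega_m)\le-c|m|^2 .$$
In case (II), $\tau$ is real. In both cases $|e^{-N\beta m\cdot\ell}|=1$, so the theta series converge uniformly in $N$.

## 3. Steepest descent in Jacobi coordinates

Let $N\log N\le M\le2N\log N$, and introduce the entire cutoff
$$\chi_a(x)=\sqrt{M/\pi}\int_{-a}^ae^{-M(x-s)^2}ds .$$
It satisfies $|\chi_a(x)|\le e^{M(\Im x)^2}$. With $E(x)=e^{M(\Im x)^2-M(|\Re x|-a)^2}$, we also have
$$|\chi_a|\le E\ \text{ if }|\Re x|\ge a,\qquad|1-\chi_a|\le E\ \text{ if }|\Re x|\le a,\qquad|\chi_a'|\le2\sqrt M\,E.\tag{10}$$
Put
$$X=\prod_{h,i}\chi_a(x_{h,i}),\qquad\langle F\rangle=\int_{I^N}F\,X\,\pi_{\mathbf n}\,dx .$$

**Proposition 6.** Fix $A>0$. Suppose $\sum n_h=N$, $|m|^2\le AN$ and $0\le t\le1$. Let $F$ be holomorphic on $\Omega_r^N$, symmetric within each group of variables, and bounded by $e^{A\|\xi\|}$. Then, uniformly in these data:

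1. $|\langle Fe^{tbQ}\rangle|\le N^Ce^{-ct|m|^2}$.
2. The same integral is $O(e^{-cN})$ if $X$ is replaced by $X_\psi=\sum\psi_h(x_{h,i})\,\partial_{h,i}X$, where $\psi$ is holomorphic and bounded by one on $\Omega_r$.
3. $\langle1\rangle=1+O(e^{-cN})$.

*Proof.* **Step 1: Gaussian coordinates.** For $\beta>0$, by [DE], $\pi_n$ is the eigenvalue law of a symmetric tridiagonal matrix $J$ with independent entries. The diagonal entries have density proportional to $e^{-n\beta s^2/4}$. The entry $J_{k,k+1}>0$ has density proportional to $s^{k\beta-1}e^{-n\beta s^2/2}$. Tested against any fixed bounded symmetric function, this identity extends to $\Re\beta>0$ by analytic continuation.

Define the increasing bijection $B:\mathbb R\to(0,\infty)$ by
$$B^2-1-2\log B=s^2,$$
and put $g=\sqrt2B'/B$. Then $B(0)=g(0)=1$. The function $B$ extends holomorphically to a strip $|\Im s|<2\delta_0$, in which $B'$ and $B''$ are bounded and $g=O(1+|s|)$. This follows from the inverse function theorem. At the left end one uses $Be^{-B^2/2}=e^{-(1+s^2)/2}$, and at the right end $s=B+O(\log B/B)$.

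For each of the $q$ matrices, write the diagonal entries as $\sqrt{2/n}\,u_k$ and the off-diagonal entries as $\sqrt{k/n}\,B(u_k/\sqrt k)$. Each entry has its own coordinate. We write $u_k$ for any of the at most $2q$ coordinates attached to row $k$. There are $D=2N-q$ coordinates in all, with density
$$p(u)=c_N\,e^{-b\,u\cdot u}\prod_{\text{off-diagonal}}g(u_k/\sqrt k),\qquad|c_N|\le N^C(|b|/\pi)^{D/2}.$$
The bound on $c_N$ holds because the $k$th off-diagonal normalizing integral is
$$\sqrt{k/2}\,e^{kb}(kb)^{-kb}\Gamma(kb)=\sqrt{\pi/b}\,(1+O(1/k)).$$

**Step 2: linearization.** Put $J^0=J(0)$, so $\|J^0\|\le2$. Let $\Lambda^T\phi$ be the vector with entries $\sqrt{2/n}\,\phi'(J^0)_{kk}$ and $\sqrt{2/n}\,\phi'(J^0)_{k,k+1}$. Define $(\Lambda u)(\phi)=u\cdot\Lambda^T\phi$. Then
$$\|\Lambda u\|\le CN^{-1/2}\sum|u_k|\le C|u|.\tag{11}$$
Since $|\Lambda^Te_k|\le Ck^2$, there is also a matrix $\mathsf H\ge0$ of bounded trace such that $\|\Lambda v\|^2\le v\cdot\mathsf Hv$ for real $v$. One can take $v\cdot\mathsf Hv=C\sum e^{-ck}(\Lambda v)(e_k)^2$.

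Put $T_k=\min(\log N,\delta_0\sqrt k)$. Suppose that $|u|^2=O(N)$, that $|\Im u_k|\le T_k$, and that the spectrum of $J(\Re u)$ lies in $I$. We claim that
$$\|\xi-\Lambda u\|=O(1).\tag{12}$$
Write $\xi(\phi)=\operatorname{tr}\phi(J)-n\nu(\phi)$ as a resolvent integral over $\partial\Omega_{a+5d}$, where the resolvents are bounded. There are three errors to estimate.

* The characteristic polynomial of $J^0$ is a rescaled Hermite polynomial. Hence $G(z)=n^{-1}\operatorname{tr}(z-J^0)^{-1}$ satisfies $G^2-zG+1=-G'/n$. This gives $\operatorname{tr}\phi(J^0)-n\nu(\phi)=O(1)$.
* The second-order remainder in the resolvent expansion is $O(\|J-J^0\|_{\rm HS}^2)=O(|u|^2/N)$.
* The nonlinear part of $J_{k,k+1}$ is $O(|u_k|^2/\sqrt{kn})$, and it is multiplied by $2\phi'(J^0)_{k,k+1}=O(\sqrt{k/n})$. For the latter bound, compare $J^0$ with the block-diagonal matrix obtained by setting that pair of entries to zero. These errors sum to $O(|u|^2/N)$.

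This proves (12).

The vectors $\Lambda^Te_k$ are asymptotically orthonormal. To see this, take a real polynomial $\phi$ on one cut. Let $\hat\phi_k(s)$ and $c_k(s)$ be the Fourier coefficients of $\phi(2\sqrt s\cos\vartheta)$ and $\phi'(2\sqrt s\cos\vartheta)$. They satisfy
$$k\hat\phi_k=\sqrt s\,(c_{k-1}-c_{k+1}),\qquad\partial_s\hat\phi_k=\frac{c_{k-1}+c_{k+1}}{2\sqrt s}.$$
Hence $\partial_s\sum_{k\ge1}k\hat\phi_k^2=c_0^2+c_1^2$. Since $J^0$ is asymptotically Toeplitz near row $sn$,
$$|\Lambda^T\phi|^2\to2\int_0^1(c_0^2+c_1^2)\,ds=2\sum_{k\ge1}k\hat\phi_k(1)^2=\phi\cdot\phi .$$

**Step 3: centering.** For real $u$, put
$$\mathcal A(u)=|u|^2-t\,\Re Q(m,\Lambda u).$$
Let $y$ consist of the moments $(\Lambda u)(e_k)$ with $k\le k_0$. Then $|y|^2\le(1+o(1))|u|^2$ and $\|\Lambda u-\xi_y\|\le Ce^{-ck_0}|u|$. Taking $k_0$ large in (8) gives
$$\mathcal A(u)\ge c(|u|^2+t|m|^2).$$
The minimizer $u_*$ therefore satisfies $|u_*|^2\le Ct|m|^2$. Its stationarity equation and (11) give $|u_*|_\infty\le C$. Write
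$$\mathcal A(u_*+z)=\mathcal A(u_*)+z\cdot\mathsf Az .$$
The real symmetric matrix $\mathsf A$ satisfies $\mathsf A\ge c$ and $\mathsf A\ge1-C\mathsf H$.

**Step 4: deformation.** Let $\theta=\tan(\frac12\arg\beta)\in(-1,1)$. An elementary computation gives
$$b_s:=\Re\big[b(1-is\theta)^2\big]\ge\Re b\quad(0\le s\le1),\qquad b_1=|b|\,|1-i\theta|^2.\tag{13}$$
For real $v$, let $\hat v_k$ be the point of $[-T_k,T_k]$ nearest to $v_k$. Fix a large constant $A'$ and set
$$\lambda(v)=\lambda_1(|v|^2/N)\,\lambda_2\big(\max_h\|J_h(u_*+v)\|\big).$$
Here $\lambda_1,\lambda_2$ are continuous and piecewise linear. They decrease from $1$ to $0$ on $[A',2A']$ and on $[a+2d,a+3d]$ respectively, and are constant elsewhere. Replace the real contour by
$$u=u_*+v-i\theta\lambda(v)\hat v.\tag{14}$$

Along the linear homotopy, $\|J(u)-J(\Re u)\|\le\eta:=CN^{-1/2}\log N$. So the eigenvalues stay in $\Omega_r$, and the integrand, being symmetric in them, is holomorphic in $u$. The deformation is Lipschitz and is supported in a compact subset of the interior of the integration domain. By Stokes' theorem it preserves the integral.

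The Jacobian matrix is diagonal plus rank one, and its determinant is $O(2^D)$. Let $\Sigma$ be the set of coordinates with $|v_k|>T_k$. Almost everywhere on $\{\lambda=1\}$, the determinant has modulus $|1-i\theta|^{D-|\Sigma|}$.

In case (I), $\theta=0$ and nothing is deformed. In case (II), $Q$ has real coefficients. So in both cases, with $z=u-u_*$,
$$\Re\big[-b\,u\cdot u+tbQ(m,\Lambda u)\big]=-\Re\big[b\mathcal A(u_*)+b\,z\cdot\mathsf Az\big].$$

**Step 5: the integrand when $|v|^2\le2A'N$.** Split $v=v'+v''$, where $v''$ is the part on $\Sigma$. We have
$$|\Sigma|\le C\log^2N+|v|^2/\log^2N=o(N).$$
By (11), the part $z''$ of $z$ on $\Sigma$ satisfies $\|\Lambda z''\|=o(1)|v''|$. Outside $\Sigma$ we have $z=(1-i\theta\lambda)v'$. Thus (13) gives
$$\Re(b\,z\cdot\mathsf Az)\ge b_\lambda\,v'\cdot\mathsf Av'+\tfrac12\Re b\,|v''|^2-o(1)\|\Lambda v'\|^2 .$$

Fix a small $\delta>0$. By (12), the factor $F$ and the replacement of $\xi$ by $\Lambda u$ in $Q$ together add to the exponent at most
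$$C(1+\|\Lambda u\|+t|m|)\le C_\delta+\delta\big(t|m|^2+\|\Lambda v'\|^2+|v''|^2\big).$$

In the strip, $|g(s)|\le\exp(g'(0)\Re s+C|s|^2)$. Use this for $k\ge C/\delta$, and use $g=O(1+|s|)$ for the remaining $k$. This gives
$$\log\prod|g(u_k/\sqrt k)|\le C_\delta+\mathsf l\cdot\Re u+\sum\min(\delta,C/k)\,|u_k|^2,$$
where $\mathsf l$ is a real vector with $|\mathsf l|^2\le C\log N$. Combining these estimates, we obtain
$$
|p(u)Fe^{tbQ}|\le N^C\Big(\frac{|b|}\pi\Big)^{D/2}\exp\Big\{-ct|m|^2-v'\cdot(b_\lambda\mathsf A-\mathsf E)v'+\mathsf l\cdot v'-c|v''|^2\Big\}.\tag{15}
$$
Here $\mathsf E\ge0$, $\|\mathsf E\|\le C\delta$ and $\operatorname{tr}\mathsf E\le C\log N$. Choose $\delta$ so that $b_\lambda\mathsf A-\mathsf E\ge c$. The constants $c$ do not depend on $A'$.

It remains to bound the cutoff. By the Hoffman–Wielandt inequality, only $O(1)$ eigenvalues of $J(\Re u)$ lie outside any fixed neighbourhood of $[-2,2]$. The eigenvalues of $J(u)$ lie in the discs of radius $\eta$ about those of $J(\Re u)$. By continuity, each connected component of the union of these discs contains equally many eigenvalues of the two matrices. Thus (10) gives
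$$|X|+|X_\psi|\le e^{C\log^3N}.\tag{16}$$
If $\lambda_2<1$, then (16) holds with an additional factor $e^{-Md^2}$. If $|v|_\infty\le c_0\sqrt N$ with $c_0$ small, then all eigenvalues satisfy $|\Re x|<a-d$, so
$$X=1+O(e^{-N}),\qquad X_\psi=O(e^{-N}).\tag{17}$$

**Step 6: integration.** There are four regions.

(a) *$|v|^2\ge2A'N$.* The contour is real here, and $|p|$ is at most $C^N$ times the density at inverse temperature $\Re\beta$. By (6) at that temperature, the part with $\|\xi\|^2\ge A''N$ contributes $O(e^{-N})$ if $A''$ is large. On the rest, $|Fe^{tbQ}|\le e^{CN}$ with $C$ independent of $A'$. The Gaussian tail of $p$ then gives $O(e^{-N})$ if $A'$ is large.

(b) *$A'N\le|v|^2\le2A'N$.* By (15) and (16), this region contributes $O(e^{-N})$ if $A'$ is large.

(c) *$|v|^2\le A'N$ and $\lambda<1$.* Then $\lambda_2<1$, and the contribution is at most $e^{CN-Md^2}$.

(d) *$\lambda=1$.* Fix $\Sigma$ and integrate (15) over $v'$. The matrix $\mathsf A-\mathsf E/b_1$ is bounded below by $c$. It is also bounded below by the identity minus a positive matrix of trace $O(\log N)$. Its principal submatrices therefore have determinant at least $N^{-C}$. The linear term $\mathsf l\cdot v'$ costs another factor $N^C$.

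By (13), the Jacobian cancels the remaining Gaussian normalizations exactly, since
$$|1-i\theta|\sqrt{\pi/b_1}\,\sqrt{|b|/\pi}=1.$$
Each coordinate in $\Sigma$ contributes at most $Ce^{-cT_k^2}$. Summing over $\Sigma$ costs $\prod(1+Ce^{-cT_k^2})\le C$. Hence the absolute integral without the cutoff is at most $N^Ce^{-ct|m|^2}$.

The part with $|v|_\infty>c_0\sqrt N$ has $|v''|^2\ge c_0^2N$. It gains a factor $e^{-cN}$, which absorbs (16). On the remaining part we use (17). Since $|m|^2\le AN$, this proves assertions 1 and 2.

For assertion 3, take $t=0$ and $F=1$, so that $u_*=0$. In the identity $\int_{\mathbb R^D}p=1$, deform each coordinate as in (14) with $\lambda\equiv1$. Now (15) holds for all $v$, because the restrictions on $v$ were used only to treat $Q$ and $F$. Outside $\{|v|^2\le A'N,\ |v|_\infty\le c_0\sqrt N\}$, both this integral and $\langle1\rangle$ receive a contribution $O(e^{-cN})$. On that set the two contours coincide and (17) applies. ∎

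## 4. Localization

Particles away from the cuts need care. For complex $\beta$, the absolute value of their contribution can exceed $|Z_N|$.

**Lemma 7.** For suitable $a,d,A$, and $M=N\log N$,
$$Z_N=\sum_{\substack{\sum n_h=N\\|m|^2\le AN}}\frac{N!\,\Pi(\mathbf n)}{\prod n_h!}\,\langle e^S\rangle+O(|\mathcal N|e^{-cN}).$$

*Proof.* Put $r_1=(2+r_0)/2$ and call $\bigcup\gamma_h([-r_1,r_1])$ the *core*. Outside the core, $\Psi\ge c$ on $\Gamma$. By Lemma 5, $\int|W|\,|dz|\le|\mathcal N|e^{CN}$. The same lemma gives constants $p_0,A$ for which the following configurations have absolute integral $O(|\mathcal N|e^{-N})$:

* those with more than $p_0$ particles outside the core;
* those with at most $p_0$ particles outside the core and $|m|^2>AN$, however those particles are counted in $\mathbf n$.

Put $a_j=r_0-8d(j+1)$ for $0\le j\le p_0+1$, with $d$ so small that $a_{p_0+1}-d>r_1$. Define $\tilde\chi_j$ on $\Gamma$ by $\tilde\chi_j(\gamma_h(x))=\chi_{a_j}(x)$ for $|x|\le a_j+4d$, and $\tilde\chi_j=0$ elsewhere. These functions decrease with $j$.

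Attach an independent uniform mark $s_i\in[0,1]$ to each particle, and let $O_j=\{i:s_i>\tilde\chi_j(z_i)\}$. The sets $O_j$ increase with $j$. A particle in the core belongs to $O_{p_0+1}$ with probability at most $e^{-Md^2}$. So, up to a negligible absolute error, there is a first $j\in\{1,\dots,p_0+1\}$ with $O_j=O_{j-1}=:O$, and $p:=|O|\le p_0$.

For fixed $j$ and $O$, this event factorizes. The particles outside $O$ receive the weight $\prod\tilde\chi_j(z_i)$, and all other conditions concern only the particles in $O$. The term $O=\emptyset$, which forces $j=1$, is the sum in the statement with $a=a_1$.

Now let $p\ge1$. By (10), we may assume at negligible absolute cost that the positions $y_1,\dots,y_p$ of the particles in $O$ lie outside $\bigcup\gamma_h([-a_{j-1}+d,a_{j-1}-d])$. Fix these positions. The functions $L(y_l,\gamma_h(\cdot))$ are holomorphic on $\Omega_{a_j+6d}$. Their derivatives are uniformly bounded there, and their size is $O(\log(2+|y_l|))$.

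Apply the computation (3) to the other $N-p$ particles. Now $\sum m_h=-p$, and there is an extra factor
$$\exp\Big\{\beta\sum_{l<l'}L(y_l,y_{l'})+\sum_l\Big[f(y_l)-N\beta\Phi(y_l)+\beta(\xi+m\nu)\big(L(y_l,\gamma(\cdot))\big)\Big]\Big\}.$$
Use Proposition 6 with $N-p$ in place of $N$, and hence with $m+p\epsilon$ in place of $m$. This change of $m$ alters $Q$ by $O(1+|m|+\|\xi\|)$. All additional dependence on $\xi$ therefore goes into an admissible $F$. Moreover,
$$\Big|e^{-N\beta m\cdot\ell}\prod_le^{-N\beta\Phi(y_l)}\Big|=e^{-N\Re\beta\sum\Psi(y_l)}.$$
By (4), the integral over the $N-p$ particles, including the combinatorial factors, is at most
$$|\mathcal N|\prod_l\exp\big\{-N\Re\beta\,\Psi(y_l)+|f(y_l)|+C\sqrt N\log(2+|y_l|)\big\}.$$
Integrating over the $y_l$ and summing over $j$, $p$ and $\mathbf n$ gives $O(|\mathcal N|e^{-cN})$. ∎

## 5. Proof of Theorem 1

Fix the order $k$. By (4) and Proposition 6, the terms of Lemma 7 with $|m|^2>A_1\log N$ contribute $O(|\mathcal N|N^{-k-1})$ if $A_1$ is large. The corresponding tails of the theta series are negligible too. So assume $|m|^2\le A_1\log N$.

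**Loop equations.** Given $\phi$ holomorphic near $\overline\Omega_r$, define on each cut
$$\psi(x)=\frac2\pi\int_{-2}^2\frac{\phi(x)-\phi(y)}{x-y}\frac{dy}{\sqrt{4-y^2}},\qquad\partial\psi(x,y)=\frac{\psi(x)-\psi(y)}{x-y}.$$
With $x=2\cos\vartheta$, the map $\phi\mapsto\psi$ sends $\cos j\vartheta$ to $\sin j\vartheta/\sin\vartheta$. Checking on this basis gives
$$\frac x2\psi-\int\partial\psi(x,y)\,d\nu(y)=\phi+\text{const},\qquad\nu(\psi\,\phi_1')=\phi\cdot\phi_1,\qquad\frac{1-b}\beta\nu(\psi')=\bar y\cdot\phi .$$
Here $\phi_1$ is any holomorphic function, and $\beta\bar y_j=(1-b)\sqrt{2/j}\,\mathbf 1_{j\text{ even}}$. Thus $\beta\bar y$ is the coefficient sequence of $(b-1)\log(d\nu/dx)$.

Call $P$ a *polynomial* if it is a finite sum of terms $\xi^{\otimes j}(P^{(j)})$ whose kernels are holomorphic near $\overline\Omega_r^{\,j}$ and polynomial in $m$. Expanding the kernels in Chebyshev series reduces statements about polynomials to statements about products of linear statistics. Define $\nabla\xi(\phi)=\phi$, and extend $\nabla$ by the chain rule.

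For $F=Pe^{tS}$, integrate $\sum_{h,i}(\beta n_h)^{-1}\partial_{h,i}\big(\psi_h(x_{h,i})FX\pi_{\mathbf n}\big)$ over $I^N$. The boundary terms are negligible by (6) and (10). The terms containing a derivative of $X$ are negligible by Proposition 6(2). We obtain
$$\langle\xi(\phi)F\rangle=\big\langle(\bar y\cdot\phi)F+\beta^{-1}\phi\cdot\nabla F\big\rangle+\sum_h\frac{\langle R_h\rangle}{\beta n_h}+O(e^{-cN}),$$
where
$$R_h=\big[b\,\xi_h^{\otimes2}(\partial\psi_h)+(1-b)\xi_h(\psi_h')\big]F+\xi_h\big(\psi_h(\nabla F)_h'\big).$$

Write $[P]_t=\langle Pe^{tS}\rangle$. We have $\nabla S=\beta K\xi+\beta\phi_m+w$. Apply the last identity to $\tilde\phi=(1-t\mathsf K)^{-1}\phi$, which is holomorphic near $\overline\Omega_r$ because $\tilde\phi=\phi+t\mathsf K\tilde\phi$. This gives
$$
[\xi(\phi)P]_t=(y_t\cdot\phi)[P]_t+\beta^{-1}[\tilde\phi\cdot\nabla P]_t+\sum_hn_h^{-1}[\tilde P_h]_t+O(e^{-cN}),\tag{18}
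$$
where $\deg\tilde P_h\le\deg P+2$ and
$$y_t=\bar y+t(1-t\mathsf K)^{-1}\mathsf p,\qquad\mathsf p=\mathsf K\bar y+\phi_m+w/\beta .$$

Each application of (18) either lowers the degree, or gains a factor $n_h^{-1}$ while raising the degree by at most one. By Proposition 6(1), every polynomial satisfies $[P]_t=O_P(N^C)$ with an exponent $C$ independent of $P$.

**A differential equation.** Put $\mathcal M(t)=[1]_t$, so that $\mathcal M'=[S]_t$. For any $k'$, finitely many iterations of (18) give
$$\mathcal M'(t)=\Big(\sum_{|\mathbf j|\le k'}a_{\mathbf j}(t,m)\,\mathbf n^{-\mathbf j}\Big)\mathcal M(t)+O(N^{C-k'}).\tag{19}$$
The sum is over multi-indices $\mathbf j\in\mathbb N^q$. The coefficients are polynomials in $m$, continuous in $t$, and independent of $N$ and $k'$.

The first two terms of (18) are Wick's recursion with mean $y_t$ and covariance $\beta^{-1}(1-t\mathsf K)^{-1}$. Regarding $S$ as a function of the moments of $\xi$, we get
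$$a_0=S(y_t)+\tfrac12\operatorname{tr}\big[\mathsf K(1-t\mathsf K)^{-1}\big].$$
Hence the coefficient of $\mathcal M$ in (19) has modulus at most $C(1+|m|^2)+o(1)$, with $C$ independent of $k'$. Since $\mathcal M(0)=1+O(e^{-cN})$, variation of constants gives
$$\langle e^S\rangle=\exp\Big(\sum_{|\mathbf j|\le k'}\mathbf n^{-\mathbf j}\int_0^1a_{\mathbf j}\,dt\Big)+O(N^{C'-k'}).\tag{20}$$
The exponent $C'$ depends on $A_1$ but not on $k'$.

**The leading term.** Direct differentiation in $t$ shows that
$$\int_0^1a_0\,dt=-\tfrac12\log\det(1-\mathsf K)+S(\bar y)+b\,\mathsf p\cdot(1-\mathsf K)^{-1}\mathsf p .$$
By (9), the part of this expression that depends on $m$ is
$$b\tau(m)+y_*\cdot(w+\beta\bar y).$$
Add the term $\sum m_h[(b-1)\log\epsilon_h+\nu(w_h)]$ from (4). Using $\sum m_h=0$ and $\rho\circ\gamma_h=\epsilon_h(d\nu/dx)/\gamma_h'$, the result is
$$b\tau(m)+\omega_m\big(f+(b-1)\log\rho\big).$$

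Finally, take $k'$ large, substitute $n_h=N\epsilon_h+m_h$, and expand the product of (4) and (20) in powers of $1/N$. Summing over $m$ in Lemma 7 proves the theorem, with
$$C_*=C_0\exp\int_0^1a_0(t,0)\,dt.\qquad∎$$

## 6. Proof of Theorem 2

We use [KS, Theorem 2.3], whose potential is our $2V$. It states that the maximum defining $\mathcal E(V)$ is attained by some $\Gamma_0$. For the equilibrium measure $\mu$ of $\Gamma_0$, the function
$$R(z)=\Big(V'(z)-\int\frac{d\mu(w)}{z-w}\Big)^2$$
is a monic polynomial of degree $2\kappa-2$. The support $\sigma$ is a finite union of analytic critical trajectories of $-R\,dz^2$, and $d\mu=(\pi i)^{-1}\sqrt R_+\,dz$.

Define $\Psi=\Re V-\int\log|\cdot-w|\,d\mu(w)-\text{const}$ on all of $\mathbb C$, with the constant chosen so that $\Psi=0$ on $\sigma$. Then $\Psi\ge0$ on $\Gamma_0$. The function $\Psi$ is continuous and superharmonic. Off $\sigma$ it is locally the real part of a primitive of $\sqrt R$. Near a point $z_0\in\sigma$ with $R(z_0)\ne0$, it equals $-|\Re\int_{z_0}^z\sqrt R|$.

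Two consequences follow. Every zero of $R$ of odd order lies in $\sigma$. Also, $\Re\int\sqrt R\,dz=0$ along any path joining two points of $\{\Psi=0\}$ whose interior avoids the zeros of $R$.

Call $V$ *exceptional* if $R$ has a multiple zero at which $\Psi=0$.

### 6.1 Exceptional potentials are rare

Consider the polynomials $R=\prod_{j=1}^s(z-z_j)^{k_j}$ with fixed multiplicities and distinct roots. Join $z_1$ to the other roots by simple paths that meet only at $z_1$. We claim that
$$z_1,\qquad \pi_j=\int_{z_1}^{z_j}\sqrt R\,dz\quad(2\le j\le s)$$
are local holomorphic coordinates on this family.

Suppose a tangent vector $(\dot z_j)$ annihilates all these functions. Put
$$H(z)=\frac1{\sqrt{R(z)}}\int_{z_1}^z\frac{\dot R}{2\sqrt R}\,dw .$$
Since $\dot\pi_j=0$, the integral vanishes at each $z_j$, approached along the chosen path. So $H$ is holomorphic near $z_j$, with $H(z_j)=-\dot z_j$. Loops about the $z_j$ along these paths generate the fundamental group of the punctured plane, so $H$ is single-valued and entire. It is bounded at infinity, hence constant. As $H(z_1)=0$, all $\dot z_j$ vanish. This proves the claim.

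Now let $R$ come from an exceptional $V$. Let $z_1,\dots,z_{s_0}$ be its roots on $\{\Psi=0\}$. The other $s_1=s-s_0$ roots have even multiplicity, and one of the first $s_0$ is multiple. Therefore
$$s_0+2s_1\le2\kappa-3.$$
The equations $\Re\pi_j=0$ for $2\le j\le s_0$ define a real-analytic manifold of dimension $s_0+2s_1+1$.

In addition, the coefficient of $1/z$ in $\sqrt R$ at infinity equals $-1$. Dilating the roots by $t>0$ preserves the manifold and multiplies this coefficient by $t^\kappa$. So the real part of this equation lowers the dimension by one.

Finally, $V'$ is the polynomial part of $\sqrt R$. The exceptional potentials therefore lie in countably many analytic images of manifolds of dimension at most $2\kappa-3$. The space $\mathcal V$ has real dimension $2\kappa-2$.

### 6.2 All other potentials have a regular pair

Let $V$ be non-exceptional. Call the components of $\{\Psi>0\}$ *lands*. A point with $\Psi=0$ is of one of three types.

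* It lies off $\sigma$. Then $\nabla\Psi\ne0$ there, and the point borders exactly one land.
* It lies in $\sigma$ and $R\ne0$. Then $\Psi<0$ on both sides of $\sigma$.
* It is a simple zero of $R$. In a local conformal coordinate, $|\Psi|=|\Re\zeta^{3/2}|$, which gives three sectors. Superharmonicity forbids two adjacent positive sectors. So either one sector is positive and the point is an endpoint of $\sigma$, or none is and three arcs of $\sigma$ meet there.

Thus $\{\Psi\ge0\}$ is the locally finite union of the arcs of $\sigma$ and the closures of the lands. These closures are pairwise disjoint and meet $\sigma$ only at its endpoints.

The connected set $\Gamma_0\subset\{\Psi\ge0\}$ meets the lands containing the far parts of the two prescribed rays. So these lands are joined by a chain of arcs and lands. A shortest such chain yields a simple admissible curve $\Gamma$, made of arcs of $\sigma$ and smooth arcs inside lands. We choose the latter to end along the prescribed rays and to leave each endpoint along the analytic continuation of $\sigma$, which bisects the positive sector.

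Let $\mu'$ be the equilibrium measure of $\Gamma$. By the maximality of $\Gamma_0$,
$$0\ge I_V[\mu']-I_V[\mu]=2\mu'(\Psi)+\mathcal D(\mu'-\mu).$$
Both terms on the right are non-negative, so $\mu'=\mu$ and $\sigma\subset\Gamma$. Since $\Gamma$ is simple, $\sigma$ has no triple point. Hence $\Gamma$ is a smooth contour, and $\Psi>0$ on $\Gamma\setminus\sigma$.

Along each cut, $\Phi'=\frac12(\sqrt R_++\sqrt R_-)=0$. This proves (R2).

For (R1), define $\gamma_h$ by matching the distribution functions of $\epsilon_h\nu$ and $\mu|_{\sigma_h}$, as in [GKL]. At interior points both functions are locally biholomorphic. At an endpoint both have the form $\zeta^{3/2}$ in a local conformal coordinate. So $\gamma_h$ extends injectively and holomorphically near $[-2,2]$, and it maps a real neighbourhood into $\Gamma$. Finally, $\Re\mathcal I=I_V[\mu]=\mathcal E(V)$. ∎

## 7. Proofs of Theorem 3 and Corollary 4

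**Local limits.** Let $V$ have a regular pair, and fix $\beta>0$. Note that $Z_N(\beta,V;f)=Z_N(\beta,V-f/(N\beta))$. By Theorem 1,
$$Y_N(f):=Z_N(\beta,V;f)/\mathcal N=C_*\Theta_N[1]+O(1/N)$$
locally uniformly on $\mathcal P$.

The map sending $f$ to the linear form $m\mapsto\omega_m(f)$ is onto the dual of $\{\sum m_h=0\}$. Indeed, (R2) implies that $(V'-\int\frac{d\mu(w)}{z-w})^2$ is a polynomial of degree $2\kappa-2$ vanishing at the $2q$ endpoints, so $q\le\kappa-1$. If $\omega_m$ annihilates $\mathcal P$, its Cauchy transform is therefore $O(z^{-q-1})$. This transform is a constant multiple of $p/\sqrt\Delta$, so $p=0$ and $m=0$.

The characteristics of $\Theta_N[1]$ range over a compact torus. Hence every subsequence of $(Y_N)$ has a further subsequence that converges locally uniformly. The limit is a nowhere-vanishing function times a Riemann theta function of $q-1$ variables, composed with a surjective affine map. Such a limit is not identically zero, and it has zeros exactly when $q\ge2$. Hurwitz's theorem proves part 3 of Theorem 3.

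**Almost-everywhere asymptotics.** Let $\mathcal V_j$ be the set of non-exceptional $V$ such that, for all $N\ge j$,
$$\sup_{|f|\le10}|Y_N|\le j,\qquad\sup_{|f|\le1}|Y_N|\ge1/j .$$
By the compactness just proved, these sets cover the non-exceptional potentials. For $V\in\mathcal V_j$, Cartan's lemma on complex lines gives
$$\operatorname{vol}\{|f|\le1:\log|Y_N(f)|<-s\}\le C_je^{-c_js}.\tag{21}$$

Let $h_N(V)$ be the mean of $\log|Z_N|$ over the ball of radius $1/(N\beta)$ about $V$. The function $\log|\mathcal N|$ is affine in $f$. So for $V\in\mathcal V_j$, (21) gives
$$h_N(V)=-bN^2\mathcal E(V)+bN\log N+N\Re\mathcal F+O(\log N).$$
For the same reason, throughout that ball,
$$\log|Z_N|-h_N\ge\log|Y_N|-\log j.$$

By (21), for a large constant $C_j'$, the set $E_N=\{\log|Z_N|<h_N-C_j'\log N\}$ occupies a fraction $O(N^{-2})$ of the ball. Cover any bounded part of $\mathcal V_j$ by such balls, centred in $\mathcal V_j$ and with bounded overlap. Its intersection with $E_N$ then has outer measure $O(N^{-2})$. By the Borel–Cantelli lemma, almost every $V\in\mathcal V_j$ belongs to only finitely many $E_N$.

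This is the lower bound in part 1. The upper bound follows from Theorems 1 and 2.

**Distribution of zeros.** The functions $N^{-2}\log|Z_N|$ are plurisubharmonic on $\mathcal V$. They are locally uniformly bounded above, as one sees from $|z-w|\le(1+|z|)(1+|w|)$ on a fixed contour. By part 1, they converge almost everywhere to the finite function $-b\mathcal E$. The compactness theorem for subharmonic functions [H, Theorem 4.1.9] upgrades this to convergence in $L^1_{\rm loc}$. The Poincaré–Lelong formula $[Z_N=0]=\frac i\pi\partial\bar\partial\log|Z_N|$ then gives part 2. ∎

**Proof of Corollary 4.** In case (II), $m\cdot\ell=0$. Take $f=0$. By Theorem 1, the functions $Z_N/(C_*\mathcal N)$ form a normal family on $\{\Re\beta>0\}$. Each subsequential limit is a theta series whose terms are positive for real $\beta$, so it is not identically zero. If $q=1$, the limit is $1$. Hurwitz's theorem gives both assertions. ∎

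## References

[BBDY] A. Barhoumi, P. Bleher, A. Deaño, M. Yattselev, *Investigation of the two-cut phase region in the complex cubic ensemble of random matrices*, arXiv:2201.12871.

[Be] M. Bertola, *Boutroux curves with external field: equilibrium measures without a minimization problem*, arXiv:0705.3062.

[BBGMT] M. Bertola, P. Bleher, R. Gharakhloo, K. McLaughlin, A. Tovbis, *Openness of regular regimes of complex random matrix models*, arXiv:2203.11348.

[BM] M. Bertola, M. Y. Mo, *Commuting difference operators, spinor bundles and the asymptotics of orthogonal polynomials with respect to varying complex weights*, Adv. Math. 220 (2009).

[BDY] P. Bleher, A. Deaño, M. Yattselev, *Topological expansion in the complex cubic log-gas model. One-cut case*, arXiv:1606.04303.

[BGM] P. Bleher, R. Gharakhloo, K. McLaughlin, *Phase diagram and topological expansion in the complex quartic random matrix model*, arXiv:2112.09412.

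[BDE] G. Bonnet, F. David, B. Eynard, *Breakdown of universality in multi-cut matrix models*, J. Phys. A 33 (2000).

[BG] G. Borot, A. Guionnet, *Asymptotic expansion of β matrix models in the multi-cut regime*, Forum Math. Sigma 12 (2024), e13.

[CFWW] C. Charlier, B. Fahs, C. Webb, M. D. Wong, *Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher–Hartwig singularities*, arXiv:2111.08395.

[CGM] T. Claeys, T. Grava, K. McLaughlin, *Asymptotics for the partition function in two-cut random matrix models*, arXiv:1410.7001.

[DE] I. Dumitriu, A. Edelman, *Matrix models for beta ensembles*, J. Math. Phys. 43 (2002).

[E] B. Eynard, *Large N expansion of convergent matrix integrals, holomorphic anomalies, and background independence*, arXiv:0802.1788.

[GKL] A. Guionnet, K. Kozlowski, A. Little, *Asymptotic expansion of the partition function for β-ensembles with complex potentials*, arXiv:2411.10610.

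[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[J] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).

[KRV] M. Krishnapur, B. Rider, B. Virág, *Universality of the stochastic Airy operator*, Comm. Pure Appl. Math. 69 (2016).

[KM] A. Kuijlaars, K. McLaughlin, *Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields*, Comm. Pure Appl. Math. 53 (2000).

[KS] A. Kuijlaars, G. Silva, *S-curves in polynomial external fields*, J. Approx. Theory 191 (2015); arXiv:1311.7026.

[S] M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, J. Math. Phys. 55 (2014).
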